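\documentclass[10pt,a4paper]{article}
\usepackage[margin=2.54cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem{proposition}[lemma]{Proposition}
\newtheorem{definition}[lemma]{Definition}
\newtheorem{remark}[lemma]{Remark}
\numberwithin{equation}{section}
\newcommand{\T}{\mathbb T}\newcommand{\Z}{\mathbb Z}\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}\newcommand{\Q}{\mathbb Q}
\newcommand{\im}{{\rm i}}\newcommand{\e}{\varepsilon}
\newcommand{\Y}{\mathcal Y}\newcommand{\cI}{\mathcal I}\newcommand{\cC}{\mathcal C}
\newcommand{\cG}{\mathcal G}\newcommand{\cS}{\mathcal S}\newcommand{\cH}{\mathcal H}
\newcommand{\cF}{\mathcal F}\newcommand{\cL}{\mathcal L}
\newcommand{\D}{\mathsf D}\newcommand{\sx}{\mathsf x}\newcommand{\st}{\mathsf t}
\newcommand{\sz}{\mathsf z}\newcommand{\sw}{\mathsf w}
\newcommand{\la}{\langle}\newcommand{\ra}{\rangle}

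\title{Stability of finite gap solutions of the cubic Nonlinear\\
Schr\"odinger equation on $\T^d$ for arbitrarily long polynomial times}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study the finite gap tori of the one dimensional defocusing cubic NLS as invariant sets of the same equation on $\T^d$, $d\ge2$. For every finite support we find a set of tori, of positive measure, such that a solution starting at distance $\delta$ in $H^p$ stays at distance $O(\delta)$ for a time $\delta^{-N(p)}$. Here $N(p)>2$ for all $p>d/2$, and $N(p)\to\infty$ as $p\to\infty$. The tori do not depend on $p$. They lie near plane waves, whose amplitude need not be small. Maspero and Procesi obtained the time $\delta^{-2}$, for small tori with generic support, and asked whether it can be improved. The proof rests on Melnikov conditions of all orders, which follow from the linear independence of the normal frequencies and from a quasi-analyticity property of their dependence on the actions.
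\end{abstract}

\tableofcontents

\section{Introduction and main result}
\subsection{The stability problem}

Consider the equation
\begin{equation}\label{NLS}
\im\partial_tv=-\Delta v+|v|^2v,\qquad (x,y)\in\T\times\T^{d-1},\quad \T=\R/2\pi\Z,\quad d\ge2 .
\end{equation}
Its solutions that do not depend on $y$ solve the integrable NLS on the circle. The Birkhoff map $\Phi:q\mapsto(z_m)_{m\in\Z}$ of Gr\'ebert and Kappeler \cite{GK} conjugates the latter to $\im\dot z_m=\omega_mz_m$, with frequencies depending only on the actions $|z_m|^2$. Given a support $\cS_0=\{m_0<\dots<m_g\}\subset\Z$ and $I\in\R_{>0}^{g+1}$, the \emph{finite gap torus}
\[
\mathtt T(\cS_0,I)=\Phi^{-1}\{|z_{m_i}|^2=I_{m_i}\text{ for }0\le i\le g,\quad z_m=0\text{ for }m\notin\cS_0\}
\]
is invariant for \eqref{NLS}. We ask how long nearby solutions, which do depend on $y$, remain close to it. For a function $v$ on $\T^d$ we write $I_m(v)$ for the actions of its average in $y$.

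\begin{definition}
A number $\rho_0>0$ is of \emph{finite type} if for every $n$ there is $C$ such that $|P(\rho_0)|\ge(1+H)^{-C}$ for all nonzero integer polynomials $P$ of degree at most $n$ with coefficients of modulus at most $H$.
\end{definition}

Such numbers are transcendental, and almost every number is of finite type (Mahler, see \cite{Bug}).

\begin{theorem}\label{main}
Let $\cS_0\subset\Z$ be any set with $g+1\ge2$ elements and let $\rho_0>0$ be of finite type. There is a set $\cI\subset\R^{g+1}_{>0}$, of density one in $\R^{g+1}_{>0}$ at the point $(\rho_0,0,\dots,0)$, with the following property. For every $I\in\cI$ and $d\ge2$ there is a function
\[
N:(d/2,\infty)\to(2,\infty),\qquad \lim_{p\to\infty}N(p)=\infty,
\]
and for every $p>d/2$ there are $C,\delta_0>0$, such that if $\delta<\delta_0$ and ${\rm dist}_{H^p}(v(0),\mathtt T(\cS_0,I))\le\delta$, then the solution of \eqref{NLS} exists for $|t|\le\delta^{-N(p)}$ and satisfies there
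\[
{\rm dist}_{H^p}(v(t),\mathtt T(\cS_0,I))\le C\delta,\qquad
\max_{m\in\cS_0}|I_m(v(t))-I_m(v(0))|\le C\delta^2 .
\]
\end{theorem}

Since $\rho_0$ can be arbitrarily small, every cube $(0,\e)^{g+1}$ contains a positive measure set of such actions.

The closest earlier result is that of Maspero and Procesi \cite[Theorem 1.3]{MP}. For $d=2$, $p>1$, a generic support and a positive measure set of small actions, they prove stability for times of order $\delta^{-2}$, assuming also that the initial actions are $\delta^2$-close to $I$. They ask whether further normal form steps are possible, and identify the obstacle: one cannot tell whether the small divisors of order four and higher vanish identically. To our knowledge $\delta^{-2}$ has remained the longest time known for $g\ge1$. Theorem \ref{main} answers their question for the tori above. It also needs no genericity of the support, no smallness of the mass and no extra condition on the initial actions.

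Two things are not proved here. We treat tori with one dominant action, and not all linearly stable tori. Moreover our constants depend on the torus, so we do not recover the uniform range $\delta\lesssim\sqrt\e$ of \cite{MP}.

We recall some related results. Faou, Gauckler and Lubich \cite{FGL} proved stability for times $\delta^{-N}$ when $g=0$, that is for plane waves, where the normal frequencies are explicit. Long time stability of KAM tori is known for equations with external parameters \cite{CLY,HSY}. Haus, Langella, Maspero and Procesi \cite{HLMP} studied a quasi-periodically forced model on $\T^2$. They imposed Melnikov conditions of any order on the divisors containing the forcing frequency, and obtained the time $\delta^{-2}$. In the opposite direction, Guardia, Hani, Haus, Maspero and Procesi \cite{GHHMP} showed that many small finite gap tori are unstable in $H^p$, $0<p<1$.

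\subsection{Scheme of the proof}

\emph{Step one: reducibility.} We introduce the adapted coordinates of \cite{MP} and diagonalize the linearized equation, perturbing from the plane wave. The normal frequencies $\Omega_{m,h}$ depend on the Fourier index $(m,n)$ through $m$ and $h=|n|^2$. They are smooth in the actions and have complete asymptotic expansions in $m$ and $h$. As in \cite{EK,MP,HLMP}, the expansions reduce infinitely many divisors to finitely many.

\emph{Step two: non-degeneracy.} On the tori with two open gaps the frequencies are analytic, and we prove that they are linearly independent. First order perturbation theory shows that the coefficients of a linear relation are odd under $m\mapsto-m$. Analytic continuation to the plane wave at the second site $\kappa$ makes them odd under $m\mapsto2\kappa-m$ as well. The two reflections generate a translation, so a finite relation must be trivial.

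\emph{Step three: quasi-analyticity.} With more gaps the frequencies are only smooth, and a relation might hold on a set of positive measure. To exclude this we construct complex curves of actions along which all resonances are real. The Luzin--Privalov theorem then carries a relation along these curves, closing one gap at a time, down to the case of step two. Uniqueness theorems of this kind in KAM theory go back to Herman; see \cite{CMS}. This step is what makes $\cI$ independent of $N$.

\emph{Step four: Birkhoff normal form.} The previous steps give Melnikov conditions of all orders, and we conclude as in \cite{BG,FG}.

\medskip
\noindent\emph{Structure of the paper.} Section \ref{s:nf} states the normal form results. Sections \ref{s:fun}--\ref{s:kam} contain step one, and Sections \ref{s:nd} and \ref{s:qa} steps two and three. The Melnikov conditions are proved in Section \ref{s:mel}, and Sections \ref{s:bnf} and \ref{s:end} conclude. Three technical points are deferred to the appendices.

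\section{A Birkhoff normal form result}\label{s:nf}

\paragraph{The Birkhoff map.} Integrals are normalized to be averages. We use the following facts; see \cite{GK}, \cite[Theorem 1.1]{KM} and \cite[Theorem 4.1]{MP}.
\begin{itemize}
\item[(B1)] $\Phi:H^s(\T)\to h^s(\Z)$, $s=0,1$, is a real analytic symplectic diffeomorphism. On $h^1$ the Hamiltonian is a real analytic function of the actions.
\item[(B2)] The mass is $\sum|z_m|^2$ and the momentum is $\sum m|z_m|^2$. Thus phase rotations and translations act on the $z_m$ as they do on Fourier coefficients.
\item[(B3)] Near $0$, $\Phi$ is the Fourier transform up to cubic terms, and $\omega_m=m^2+2\sum_kI_k-I_m$ up to terms quadratic in the actions.
\end{itemize}
The map $q\mapsto(\Phi_{m+m_0}(e^{\im m_0x}q))_m$ has properties (B1) and (B2). At $0$ it also has property (B3), because multiplication by $e^{\im m_0x}$ changes the Hamiltonian by a combination of mass and momentum. By Galilean invariance we may therefore assume
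\[
\cS_0=\{0,\kappa_1,\dots,\kappa_g\},\qquad \kappa_i>0 .
\]

\paragraph{Adapted coordinates.} We label the torus by $I=(\rho,\xi)$, where $\rho$ is the total mass and $\xi_i=I_{\kappa_i}$. We put
\[
I^0=(\rho_0,0),\qquad \mu=\omega_0,\qquad \Omega_{m,0}=\omega_m-\omega_0,\qquad \nu_i=\Omega_{\kappa_i,0}.
\]
Describe $v$ by the Birkhoff coordinates $z_m$ of its $y$-average and by its Fourier coefficients $v_{(m,n)}$, $n\neq0$. Let $\vartheta=\arg z_0$ and set
\[
\|v\|_{L^2}^2=\rho+\Y_0,\quad z_{\kappa_i}=\sqrt{\xi_i+\Y_i}\,e^{\im(\vartheta+\theta_i)},\quad
z_m=e^{\im\vartheta}a_{(m,0)}\ \ (m\notin\cS_0),\quad v_{(m,n)}=e^{\im\vartheta}a_{(m,n)} .
\]
These coordinates are symplectic and the Hamiltonian $\cH$ does not depend on $\vartheta$. The equations are $\dot\Y_0=0$, $\dot\Y_i=\partial_{\theta_i}\cH$, $\dot\theta_i=-\partial_{\Y_i}\cH$ and $\im\dot a=\partial_{\bar a}\cH$. We write $\|a\|_p^2=\sum\la j\ra^{2p}|a_j|^2$.

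\paragraph{Admissible and resonant monomials.} With $a^+=a$ and $a^-=\bar a$, consider
\begin{equation}\label{mon}
\Y^l\,e^{\im\ell\cdot\theta}\,a^{\sigma_1}_{j_1}\cdots a^{\sigma_b}_{j_b},\qquad j_i=(m_i,n_i).
\end{equation}
Its \emph{order} is $|l|+b$. It is \emph{admissible} if $(\kappa\cdot\ell,0)+\sum\sigma_ij_i=0$. It is \emph{resonant} if $\ell=0$ and its factors $a_j^\sigma$ can be grouped in pairs $a_{(m,n)}\bar a_{(m,n')}$ with $|n|=|n'|$. Resonant monomials commute with $\Y$ and with $\|a\|_p^2$. We let $\mathsf j_3$ be the third largest of the $\la j_i\ra$ if $b\ge4$, and $\mathsf j_3=1$ if $b\le3$.

\begin{theorem}\label{mel}
There is a set $\cI$ as in Theorem \ref{main} such that the following holds for $I\in\cI$.
\begin{itemize}
\item[(i)] After a symplectic change of variables, linear in $a$ and shifting $\Y$ by a quadratic form in $a$,
\begin{equation}\label{Hred}
\cH=\cH_2+\mathfrak h(\Y)+\mathcal P,\qquad \cH_2=\mu\Y_0+\sum_{i\ge1}\nu_i\Y_i+\sum_{(m,n)}\Omega_{m,|n|^2}|a_{(m,n)}|^2 .
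\end{equation}
Here $\mathfrak h=O(|\Y|^2)$, and $\mathcal P$ is regular (see Section \ref{s:fun}) and contains only monomials of order at least $3$ with $b\ge2$.
\item[(ii)] For every $r$ there are $c,\alpha>0$ such that every admissible non-resonant monomial \eqref{mon} with $2\le b\le r$ satisfies
\begin{equation}\label{melest}
\Big|\nu\cdot\ell+\sum_{i=1}^b\sigma_i\Omega_{m_i,|n_i|^2}\Big|\ge c\,\big(\la\ell\ra\,\mathsf j_3\big)^{-\alpha}.
\end{equation}
\end{itemize}
\end{theorem}

\begin{theorem}\label{bnf}
Let $I\in\cI$ and $r\ge5$. There is $\beta_r>0$ such that for all $p>d/2$ and all small $\delta$ there is a symplectic map $\mathcal T$ on $\{|\Y|+\|a\|_p\le\delta\}$ with the following properties. Both $\mathcal T$ and $\mathcal T^{-1}$ change $a$ by $O(\delta^2)$ and $\Y$ by $O(\delta^3)$. Moreover $\cH\circ\mathcal T=\cH_2+\mathcal Z+\mathcal R$, where $\mathcal Z$ commutes with $\Y$ and $\|a\|_p^2$, and
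\[
\delta\|\partial_{\bar a}\mathcal R\|_p+|\partial_\theta\mathcal R|\le C\delta^{2+N_r(p)},\qquad N_r(p)=\min\{2+\beta_r(p-d/2),\ r-2\}.
\]
\end{theorem}

\section{Functional setting}\label{s:fun}

\subsection{Regular Hamiltonians}
We call a function \emph{regular} if it is translation invariant, and bounded and analytic when $|{\rm Im}\,\theta|$, $|\Y|$ and the $\ell^1$ norms of $a,\bar a$ are small. Equivalently, it is a series of admissible monomials whose symmetrized coefficients of order $w$ are bounded by $C^{w+1}e^{-s|\ell|}$ for some $s>0$. This is essentially the class used in \cite{FG}.

\begin{lemma}\label{reg}
Let $p>d/2$.
\begin{itemize}
\item[(i)] A regular Hamiltonian has a bounded analytic vector field for $|{\rm Im}\,\theta|,|\Y|,\|a\|_p$ small.
\item[(ii)] If $F$ has order $w$, coefficients bounded by $Ae^{-s|\ell|}$, and only monomials with $\mathsf j_3>K\ge1$, then
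$\delta\|\partial_{\bar a}F\|_p+|\partial_\theta F|\le CAK^{d/2-p}\delta^w$ for $|\Y|+\|a\|_p\le\delta$.
\item[(iii)] The bracket of two regular polynomials with coefficients bounded by $A_1e^{-s|\ell|}$ and $A_2e^{-s|\ell|}$ has coefficients bounded by $CA_1A_2e^{-s|\ell|/2}$.
\end{itemize}
\end{lemma}
\begin{proof}
By admissibility, the part of $\partial_{\bar a}F$ coming from monomials with $b$ factors is dominated by a convolution of $b-1$ copies of $|a_{\pm j}|$ and of an exponentially decaying sequence. Apply Young's inequality, with the $h^p$ norm on the factor of largest index and the $\ell^1$ norm on the others. This proves (i). In (ii) one of the other factors has index larger than $K$, and $\sum_{\la j\ra>K}|a_j|\le CK^{d/2-p}\|a\|_p$. In (iii) the contracted index is determined by the remaining ones and by the splitting $\ell=\ell_1+\ell_2$.
\end{proof}

\subsection{Smooth symbols}
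Throughout, $R=m^2+h$. Let $\mathsf X=\{(m,h)\in\R^2:h\ge1\}$. We cover $\mathsf X$ by three charts:
\[
|m|\le2\ \text{ with coordinates }(m,1/R),\qquad \pm m\ge1\ \text{ with coordinates }(1/m,\ m/R).
\]
Their images are bounded Lipschitz domains. A function on $\mathsf X$ is \emph{smooth} if it is $C^\infty$ up to the boundary in each chart, and $C^k$ norms refer to these charts. The origins of the last two charts are the \emph{corners}. The function $1/R$ is smooth.

The shift $m\mapsto m+m'$ acts on $C^k$ with norm at most $C_k\la m'\ra^{C_k}$. Indeed, in the last two charts it reads
\[
(\eta_1,\eta_2)\mapsto\Big(\frac{\eta_1}{1+m'\eta_1},\ \frac{\eta_2(1+m'\eta_1)}{1+2m'\eta_2+m'^2\eta_1\eta_2}\Big),
\]
which settles the region $|m|\ge C\la m'\ra$. In the remaining region one uses the coordinates $(m,1/R)$. The change to these coordinates and the shift both have derivatives bounded by powers of $\la m'\ra$.

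\section{Preparation of the Hamiltonian}\label{s:prep}

By (B2), the torus with $\xi=0$ consists of the constants of modulus $\sqrt\rho$. On the Fourier modes $(a_j,\bar a_{-j})$ with $|j|^2=R$, the linearized equation at this plane wave has the matrix
\[
\begin{pmatrix}R+\rho&\rho\\-\rho&-R-\rho\end{pmatrix},\qquad\text{with eigenvalues }\pm\Omega^0_R,\qquad \Omega^0_R(\rho)=\sqrt{R^2+2\rho R}.
\]
The derivative $\partial_{z_m}\Phi^{-1}$ is an eigenvector. Hence $\Omega_{m,0}(\rho,0)=\Omega^0_{m^2}(\rho)$, where the sign is fixed by (B3). As observed in \cite{FGL}, the functions $\Omega_R^0$, $R=1,2,\dots$, have distinct branch points. They are therefore linearly independent modulo polynomials.

\begin{lemma}\label{birk}
Near any finite gap torus, $\Phi$ and $\Phi^{-1}$ are analytic in the $\ell^1$ and $h^p$ norms of the Fourier coefficients. The functions $\omega_m-m^2$ are analytic and bounded, uniformly in $m$, on a complex $\ell^1$ neighborhood of the plane wave.
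\end{lemma}
\begin{proof}
Let $q(\theta)$ parametrize the torus. Expand $\Phi^{-1}$ in the adapted coordinates, and $\Phi(q(\theta)+u)$ in $(\theta,u)$. Both maps are bounded and analytic in $\ell^2$ near the torus. So their coefficients of order $w$ are $O(C^we^{-s|\ell|})$, and by (B2) they conserve momentum. The proof of Lemma \ref{reg}(i) gives convergence in $\ell^1$ and $h^p$.

By Picard iteration, the NLS flow is analytic in $\ell^1$ for a short time $|t|\le t_0$. Thus $e^{\mp\im t_0\omega_m}z_m$ are analytic and bounded on a complex $\ell^1$ ball around the plane wave, uniformly in $m$. By the Schwarz lemma the same is true of $e^{\mp\im t_0\omega_m}$. Hence $\omega_m$ is analytic with bounded imaginary part. The Borel--Carath\'eodory inequality bounds its oscillation on a smaller ball. At the center, $\omega_m-m^2=\rho+\Omega^0_{m^2}-m^2$ is bounded.
\end{proof}

In particular $|\Y|+\|a\|_p$ is comparable to the $H^p$ distance from the torus.

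By (B2), the solutions on the torus are $e^{\im\vartheta}Q(\theta+\kappa x)$, with $\dot\vartheta=-\mu$ and $\dot\theta=-\nu$. We complexify the profile $Q$ and its conjugate $\widetilde Q$ by taking
\[
z_{\kappa_i}=\sz_ie^{\im\varphi_i},\qquad \bar z_{\kappa_i}=\sw_ie^{-\im\varphi_i},\qquad z_0=\bar z_0=(\rho-\sz\cdot\sw)^{1/2},\qquad\xi_i=\sz_i\sw_i .
\]
Multiplying $Q,\widetilde Q$ by reciprocal constants, we arrange that they have the same mean, close to $\sqrt\rho$. If $|\rho-\rho_0|,|\sz|,|\sw|<\e_1$ with $\e_1$ small, then $Q(\varphi)$ and $\widetilde Q(\varphi)$ are analytic for $|{\rm Im}\,\varphi|\le3$ and equal $\sqrt\rho+O(\e_1)$. The real tori correspond to $\sz=\sw=\sqrt\xi$.

The Hamiltonian is the sum of three terms: the function of the actions in (B1), the sum $\sum_{n\ne0}|j|^2|a_j|^2$, and $\frac12\int(|v|^4-|q|^4)$, where $q$ is the $y$-average of $v$. The last term is at least quadratic in the modes with $n\neq0$. By Lemma \ref{birk}, $\cH$ therefore has the form \eqref{Hred}, except that its quadratic part is not diagonal on the modes with $n\ne0$. For fixed $n$ this part generates, on $(a_{(m,n)},\bar a_{(-m,-n)})_{m\in\Z}$, the Floquet operator
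\begin{equation}\label{floq}
\cL=\im\nu\cdot\partial_\theta+\begin{pmatrix}1&0\\0&-1\end{pmatrix}
\begin{pmatrix}-\partial_x^2+h-\mu+2Q\widetilde Q&Q^2\\ \widetilde Q^2&-\partial_x^2+h-\mu+2Q\widetilde Q\end{pmatrix},\qquad h=|n|^2 .
\end{equation}

\section{KAM algorithm for the reducibility}\label{s:kam}

The harmonic $e^{\im\ell\cdot\theta}$ in \eqref{floq} maps the mode $m$ to the mode $m'=m+\kappa\cdot\ell$. Given diagonal entries $\Lambda_\pm(m,h)$, the divisors are
\[
\D=\nu\cdot\ell+\Lambda_\sigma(m,h)-\Lambda_{\sigma'}(m',h).
\]
Those with $\ell=0$ and $\sigma=\sigma'$ are trivial and are always omitted. Let $\D^0$ be the value at $I^0$ for $\Lambda_\sigma=\sigma\Omega^0_R$.

\begin{lemma}\label{base}
There are $\gamma_0,\tau_0>0$ such that $|\D^0|\ge\gamma_0\la\ell\ra^{-\tau_0}$ for all integers $m$ and $h\ge1$.
\end{lemma}
\begin{proof}
Suppose that $\D^0$ vanishes identically in $\rho$. By the independence of the $\Omega^0_R$ there are $i,k$, with $(\sigma,i)\neq(\sigma',k)$, such that
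\[
m^2+h=\kappa_i^2,\qquad m'^2+h=\kappa_k^2,\qquad m'-m=\sigma'\kappa_k-\sigma\kappa_i .
\]
The last number is nonzero because the $\kappa_i$ are positive and distinct. So $m'+m=\sigma'\kappa_k+\sigma\kappa_i$, which gives $m=\sigma\kappa_i$ and $h=0$, a contradiction. Lemma \ref{arith} now gives a lower bound that is polynomial in $\ell,m,h$.

Assume $|\D^0|\le1$. If $\sigma\ne\sigma'$, then $R\le C\la\ell\ra$. If $\sigma=\sigma'$ and $m=m'$, then $\D^0=\nu\cdot\ell$. In the remaining case $|m|\le C|\ell|$ and $\D^0=\nu\cdot\ell+\sigma(m^2-m'^2)+O(1/h)$. By Lemma \ref{arith} the main term is at least $c\la\ell\ra^{-C}$, so only $h\le C\la\ell\ra^C$ remains to be considered.
\end{proof}

Fix $\gamma=\gamma_0/8$ and $\tau$ large in terms of $\tau_0$ and $g$. Define the \emph{faces} and the function $c_\infty$ by
\[
\cF_k=\{\xi_{k+1}=\dots=\xi_g=0\},\qquad c_\infty=2\rho-\mu .
\]

\begin{proposition}\label{kam}
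There are a complex neighborhood $U$ of $I^0$ and functions $\Lambda_\pm(m,h;I)$ such that $\Lambda_\sigma-\sigma R$ is smooth on $\mathsf X\times U$, with $U$ regarded as a real domain. Put $\Omega_{m,h}=\Lambda_+(m,h)$. Call $I\in\cF_k$ \emph{$k$-good} if $|\D|\ge\gamma\la\ell\ra^{-\tau}$ for all $\ell\in\Z^k\times\{0\}$ and all integers $m$ and $h\ge1$. Then:
\begin{itemize}
\item[(i)] $\Lambda_-(m,h)=-\Omega_{-m,h}$. These functions are real for real $I$. One has $\Omega_{m,h}=\Omega^0_R$ at $\xi=0$, and $\Omega_{m,h}-R=c_\infty$ at the corners.
\item[(ii)] For integers $m,h$, the restriction of $\Omega_{m,h}$ to $\cF_k$ is a $C^\infty$ limit of functions that are holomorphic near every $k$-good point.
\item[(iii)] At $k$-good points, $\cL$ is conjugate to $\im\nu\cdot\partial_\theta+\Lambda$. At real $g$-good points with $\xi_i>0$, Theorem \ref{mel}(i) holds.
\end{itemize}
\end{proposition}
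\begin{proof}
We represent operators by families $A=(A_\ell(m,h))$ of $2\times2$ matrices, with $(m,h)\in\mathsf X$, and set
\[
(AB)_\ell(m)=\sum_{\ell'}A_{\ell-\ell'}(m+\kappa\cdot\ell')B_{\ell'}(m),\qquad \|A\|_s=\sum_\ell e^{s|\ell|}\sup|A_\ell| .
\]
The norm is submultiplicative. The symplectic matrix
\[
\frac1{2\sqrt\sx}\begin{pmatrix}1+\sx&1-\sx\\1-\sx&1+\sx\end{pmatrix},\qquad\sx=\sqrt{1+2\rho/R},
\]
is smooth on $\mathsf X$ and diagonalizes the plane wave part of $\cL$. It conjugates $\cL$ to $\im\nu\cdot\partial_\theta+\Lambda_0+P_0$, with $\Lambda_{0,\sigma}=\sigma\Omega_R^0$ and $\|P_0\|_2\le C\e_1$.

Let $s_n=1+2^{-n}$ and $N_n=4^{n+1}$. Split $P_n=[P_n]+P_n^\sharp+P_n^>$, where $[P_n]$ is the diagonal part with $\ell=0$ and $P_n^>$ is the part with $|\ell|>N_n$. Let $\chi$ be a smooth cutoff with values in $[0,1]$, equal to $0$ below $1/4$ and to $1$ above $1/2$. Let $\D_n$ be the divisors of $\Lambda_n$. For \emph{all} values of the parameters define $X_n$ entrywise, and then $\Lambda_{n+1}$ and $P_{n+1}$, by
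\begin{gather*}
X_n=\frac{\chi(|\D_n|\la\ell\ra^\tau/\gamma)}{\D_n}\,P_n^\sharp,\qquad \Lambda_{n+1}=\Lambda_n+[P_n],\\
P_{n+1}=P_n^>+\sum_{j\ge1}\frac{{\rm ad}^jP_n}{j!}-\sum_{j\ge1}\frac{{\rm ad}^jP_n^\sharp}{(j+1)!},\qquad {\rm ad}\,A=AX_n-X_nA .
\end{gather*}
Where the cutoffs equal $1$, this is the result of conjugating by $e^{X_n}$. We have
\[
\|P_{n+1}\|_{s_{n+1}}\le e^{-2^{n+1}}\|P_n\|_{s_n}+C\gamma^{-1}N_n^\tau\|P_n\|^2_{s_n}.
\]
For small $\e_1$ this gives $\|P_n\|_{s_n}\le C\e_1\exp(-(3/2)^n)$. So $\Lambda_n$ converges to a limit $\Lambda$, and $|\Lambda-\Lambda_n|\le\gamma\la N_n\ra^{-\tau}/8$. Appendix \ref{a:smooth} shows that the convergence holds in $C^\infty$.

The scheme preserves three symmetries of \eqref{floq}. The scaling $(\sz_i,\sw_i)\mapsto(\lambda_i\sz_i,\sw_i/\lambda_i)$ multiplies $P_{n,\ell}$ by $\lambda^\ell$. Hence $\Lambda$ depends only on $(\rho,\xi)$. Next, let a star denote evaluation at $(\bar\rho,\bar\sw,\bar\sz)$, and let $\boldsymbol\sigma_1,\boldsymbol\sigma_3$ be the Pauli matrices. Then $A=\Lambda_n+P_n$ satisfies
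\[
A^*_{-\ell}(m')=\boldsymbol\sigma_3\overline{A_\ell(m)}^{\,T}\boldsymbol\sigma_3,\qquad A^*_{-\ell}(-m)=-\boldsymbol\sigma_1\overline{A_\ell(m)}\boldsymbol\sigma_1,
\]
and $X_n$ satisfies the same identities with opposite signs. This gives the symmetry and reality in (i). On real tori it says that $e^{X_n}$ is real and symplectic.

At a corner the shifts act trivially, and $1/\D_n=0$ unless $\sigma=\sigma'$ and $m=m'$. So $X_n$ is diagonal there, and the diagonal entries of all commutators vanish. Hence $\Omega-R$ equals the mean of $2Q\widetilde Q-\mu$, which is $c_\infty$.

On $\cF_k$ we may take $\sz_i=\sw_i=0$ for $i>k$, so that only $\ell\in\Z^k\times\{0\}$ occurs. At a $k$-good point $|\D_n|\ge\frac34\gamma\la\ell\ra^{-\tau}$ for $|\ell|\le N_n$ and integer $m,h$. So the cutoffs of the first $n$ steps equal $1$ in a neighborhood of that point. This proves (ii).

Finally, $G=e^{X_0}e^{X_1}\cdots$ converges in $\|\cdot\|_1$ and conjugates $\cL$ to diagonal form. On a real torus we complete the linear map on $a$ to a symplectic map by the usual quadratic shift of $\Y$. This map preserves regular functions and the condition $b\ge2$, which proves (iii).
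\end{proof}

From now on $m$ and $h$ are integers. Let $\cC$ be the set of real $I\in U$ such that all divisors satisfy $|\D|\ge4\gamma\la\ell\ra^{-\tau}$. We shall use the sublevel estimate of \cite{Pya}: if $|f^{(n)}|\ge A$ on an interval, then $\{|f|\le\eta\}$ has measure at most $C_n(\eta/A)^{1/n}$ there.

\begin{lemma}\label{dens}
For each $k$, the set $\cC\cap\cF_k$ has density one at $I^0$ in the real part of $\cF_k$. All points of $\cF_1$ near $I^0$ are $1$-good, so the $\Omega_{m,h}$ are holomorphic there.
\end{lemma}
\begin{proof}
If $|I-I^0|\le\e$, then $|\D-\D^0|\le C\e\la\ell\ra$. So the conditions with $\la\ell\ra\le L:=c\,\e^{-1/(\tau_0+1)}$ hold automatically.

At $\xi=0$ we have $\partial_\rho^n\nu_i=c_n\nu_i(\kappa_i^2+2\rho)^{-n}$ with $c_n\neq0$. By the Vandermonde determinant, for each large $\ell$ there is $n\le g$ such that $|\partial_\rho^n\D|\ge c|\ell|$ near $I^0$. On a line $\xi={\rm const}$, the set $\{|\D|\le\eta\}$ thus has measure $O(\eta^{1/g})$.

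As in Lemma \ref{base}, only $O(|\ell|^2)$ divisors matter for given $\ell$, apart from those with $\sigma=\sigma'$, $m\ne m'$ and $|m|\le C|\ell|$. For these put $H=\la\ell\ra^{\tau/2g}$. We treat each $h\le H$ separately. We treat all $h>H$ together, replacing $\D$ by its limit as $h\to\infty$ with an error $O(|\ell|/H)$. The measure removed from the line is at most $C\sum_{\la\ell\ra>L}\la\ell\ra^{3-\tau/2g^2}$. This is $O(\e^2)$ for $\tau$ large.

On $\cF_1$, if $\sigma=\sigma'$ then $\D=\ell(\nu_1-\sigma\kappa_1(m+m'))+O(1)$, and $\nu_1(I^0)\notin\Z$. If $\sigma\ne\sigma'$ then $|\D|\ge\ell^2/2-C\la\ell\ra$. So the conditions with large $\ell$ hold in a full neighborhood of $I^0$.
\end{proof}

\begin{lemma}\label{exp}
There are smooth functions $c_{k,m},d^\pm_{ab},e_k$ of $I$, with $d^\pm_{00}=e_0=c_\infty$, such that for every $M$, for $h\ge1$, and with $\pm$ the sign of $m$ in the last three lines,
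\begin{align}
\Omega_{m,h}&=R+\textstyle\sum_{k<M}c_{k,m}R^{-k}+O((\la m\ra/R)^M),\label{E1}\\
\Omega_{m,h}&=R+\textstyle\sum_{a+b<M}d^\pm_{ab}\,m^{-a}(m/R)^b+O(|m|^{-M}),\label{E2}\\
c_{k,m}&=\textstyle\sum_{a<M+k}d^\pm_{ak}\,m^{k-a}+O(|m|^{-M}),\label{E3}\\
\Omega_{m,0}&=m^2+\textstyle\sum_{k<M}e_k\,m^{-k}+O(|m|^{-M}).\label{E4}
\end{align}
The errors hold in every $C^n$ norm on the real points of $U$ with $\xi_i\ge0$. The $e_k$ are analytic. The $c_{k,m}$ and $d^\pm_{ab}$ are limits in $C^\infty(U)$ of linear combinations of $1$ and the $\Omega_{m,h}$.
\end{lemma}
\begin{proof}
The first three formulas are Taylor expansions in the charts of $\mathsf X$, and hold on all of $U$. Their coefficients are recovered by extrapolation. For $d^\pm_{ab}$ one extrapolates along $h=\lambda m^2$, $\lambda=1,2,\dots$, and inverts a Vandermonde matrix in $1/(1+\lambda)$. Formula \eqref{E4} is proved in Appendix \ref{a:line}.
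\end{proof}

We call $1$, $c_\infty$, $\Omega_{m,h}$ (with $h\ge0$, $R\neq0$), $c_{k,m}$, $d^\pm_{ab}$ and $e_k$ the \emph{generators}. Their algebraic linear span is denoted by $\mathcal W$.

\section{Non-degeneracy of the frequencies}\label{s:nd}

In this section we work on $\cF_1$ and write $\kappa=\kappa_1$, $\xi=\xi_1$. The $\kappa_i$ are not ordered, so the formulas apply to each of them. We write $T_b$ for the coefficient of $\xi^b$ in a Taylor series. In these coefficients we use
\[
\nu=\Omega^0_{\kappa^2},\qquad \st=\nu/\kappa^2,\qquad \rho=\kappa^2(\st^2-1)/2,\qquad \sx=\Omega_R^0/R .
\]

\subsection{Taylor coefficients}
In the variables $(a+\bar a,a-\bar a)$ the plane wave matrix is
$A_R=\left(\begin{smallmatrix}0&R\\R+2\rho&0\end{smallmatrix}\right)$.
Its right and left eigenvectors for $\Omega_R^0$ are $(1,\sx)^T$ and $(\sx,1)/2\sx$.

\begin{lemma}\label{taylor}
For $(m,h)\ne(\kappa,0)$, the coefficient $T_b$ of $\Omega_{m,h}$ is a rational function over $\Q$ of $m,h,\Omega^0_R,\nu$, whose denominator does not vanish at $\rho_0$. For $c_{k,m}$ it is a rational function of $m,\nu$ with the same property. For the other generators it belongs to $\Q(\nu)$. The first coefficient of $\Omega_{m,h}$ is
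\begin{equation}\label{T1}
T_1(m,h)=\frac{(\sx^2-1)(\st^2-1)-2}{2\sx\st}+\frac\rho{2\sx\st}\sum_\pm\frac{2E_\pm f_\pm g_\pm+R_\pm g_\pm^2+(R_\pm+2\rho)f_\pm^2}{\Delta_\pm},
\end{equation}
where
\[
E_\pm=\Omega_R^0\pm\nu,\quad R_\pm=R\pm2\kappa m+\kappa^2,\quad\Delta_\pm=E_\pm^2-R_\pm(R_\pm+2\rho),\quad f_\pm=\sx\pm\st,\quad g_\pm=3\mp\sx\st .
\]
\end{lemma}
\begin{proof}
The function $u=Q/\sqrt\rho$ solves $-\im\nu u'=-\kappa^2u''-\mu u+\rho|u|^2u$, where $\mu$ and $\nu$ are for the moment the exact frequencies. The mean of $|u|^2$ is $1$ and the mean of $u$ is positive. Translate $\varphi$ so that the first Fourier coefficient $\e$ of $u+\bar u$ is real, and solve in powers of $\e$. The harmonics $\pm1$ of $(u+\bar u,u-\bar u)$ are $\e(1,\pm\st)+O(\e^3)$.

The recursion has a unique solution. For $|\ell|\ge2$ one inverts $\ell\nu-A_{\kappa^2\ell^2}$, whose determinant is $\kappa^4\ell^2(1-\ell^2)$. The harmonic $1$ determines the corrections to the frequency and to the first coefficient of $u-\bar u$, through a system with determinant $2\nu$. The mass constraint determines the mean of $u$, and the mean of the equation determines $\mu$. Thus all coefficients lie in $\Q[\st,1/\st]$. The momentum gives $\xi=\rho\st\e^2+O(\e^4)$, and the mean of the equation gives $\mu=\rho+\xi/\st+O(\xi^2)$.

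Now $\Omega_{m,h}$ is an eigenvalue of $\cL$ acting on functions $e^{\im mx}\psi(\theta+\kappa x)$, with an analytic eigenvector. For $h\ge1$ this follows from Proposition \ref{kam} and Lemma \ref{dens}. For $h=0$ the eigenvector is $\partial_{z_m}\Phi^{-1}$. So its Taylor series is the Rayleigh--Schr\"odinger series. Apart from $\rho,\nu,\sx,R$, the denominators are the determinants
\[
\Delta_\ell=\det\big(\Omega_R^0+\ell\nu-A_{(m+\kappa\ell)^2+h}\big),\qquad\ell\ne0 .
\]
They are nonzero at $\rho_0$. For $h\ge1$ this is Lemma \ref{base}. For $h=0$, independence of the $\Omega^0_R$ shows that $\Delta_\ell$ can vanish identically only if $m=\kappa$, and Lemma \ref{arith} applies.

To treat the other generators, expand these rational functions at infinity. For fixed $m$ one has $\Delta_\ell\sim2R\ell(\nu-2\kappa m-\kappa^2\ell)$. Along $h=\lambda m^2$ one has $\Delta_\ell\sim-4(1+\lambda)\kappa\ell m^3$.

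Finally, the perturbation of $A_R$ of order $\e$ has harmonics $\rho\e B_\pm$, where $B_\pm=\left(\begin{smallmatrix}\pm\st&1\\3&\mp\st\end{smallmatrix}\right)$. We have $B_\pm(1,\sx)^T=(f_\pm,g_\pm)^T$ and $(\sx,1)B_\mp=(g_\pm,f_\pm)$. Inserting $(E_\pm-A_{R_\pm})^{-1}$ between them gives the sum in \eqref{T1}. At order $\e^2$ the means of $2Q\widetilde Q-\mu$ and $(Q^2+\widetilde Q^2)/2$ change by $-\xi/\st$ and $-\xi\st$. They contribute $[-(1+\sx^2)/\st-\st(1-\sx^2)]/2\sx$, which is the first term.
\end{proof}

We record three consequences. First, letting $h\to\infty$, the coefficient $T_1$ of $c_{0,m}$ is
\begin{equation}\label{Tinf}
T_1(m,\infty)=-\frac1\st+\frac{4\rho}\st\sum_\pm\frac1{\pm(\nu-2\kappa m)-\kappa^2}.
\end{equation}
Second, $\Delta_+$ vanishes at $\rho=0$ only if $m=0$, and $\Delta_-$ only if $m=\kappa$ or $m(\kappa-m)=h$. For $1\le h\le\infty$ we have in these cases $\Delta_\pm\sim\pm2\rho R_\pm$, and the numerator tends to $16R_\pm$ (for $h=\infty$ use \eqref{Tinf}). Hence
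\begin{equation}\label{Tlim}
\lim_{\rho\to0}T_1(m,h)=-1+\epsilon,\qquad
\epsilon=\begin{cases}4&m=0,\\-4&m=\kappa\text{ or }m(\kappa-m)=h,\\0&\text{otherwise.}\end{cases}
\end{equation}
For $h=0$ and $m\neq\kappa$ the limit is $-1$, and $T_1(m,0)$ has no pole with $\rho>0$, by (B1). Third, put $\sx'=\Omega^0_{R_+}/R_+$. The spectral decomposition of $A_{R_+}$ shows that the singular part of the $+$ term of \eqref{T1} is
\begin{equation}\label{sing}
\frac{\mathsf g}{\delta_+},\qquad \delta_+=\Omega_R^0+\nu-\Omega^0_{R_+},\qquad
\mathsf g=\frac{\rho\,(3+\sx'(\sx+\st)-\sx\st)^2}{4\sx\st\sx'} .
\end{equation}

\subsection{Linear independence}

\begin{proposition}\label{indep}
On $\cF_1$ the functions $1$, $c_\infty$, $c_{0,0}$, $c_{k,m}$ (with $k\ge0$, $m\ne0$) and $\Omega_{m,h}$ (with $h\ge0$, $R\ne0$) are linearly independent.
\end{proposition}

\begin{proof}
By a \emph{relation} we mean an identity $\sum s_{m,h}\Omega_{m,h}+F=0$, where the sum is finite and $F$ is a linear combination of $1$, $c_\infty$ and any of the $c_{k,m}$. Its Taylor coefficients are algebraic in $\rho$, so a relation persists under analytic continuation in $\rho$. For $F$, the coefficient $T_0$ is a polynomial in $\rho$. Hence $\sum_{m^2+h=R}s_{m,h}=0$ for each $R$. The coefficient $T_1$ of $F$ is rational in $\nu$, with poles only at integers.

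\smallskip
\emph{Step 1: $s_{m,h}+s_{-m,h}=0$ whenever $R\ne\kappa^2$.}
Fix $R\ne\kappa^2$ and continue the coefficient $T_1$ of the relation around $\rho=-R/2$. This changes the sign of $\sx$ for this $R$ only. By \eqref{T1} it turns $T_1(m,h)$ into $-T_1(-m,h)$. Subtracting, we get
\[
\sum_{m^2\le R}p_m\,T_1(m,R-m^2)=0,\qquad p_m=s_{m,R-m^2}+s_{-m,R-m^2}.
\]
Suppose that $p_m\ne0$ for some $0<m<\sqrt R$, and take the largest such $m$.

For $\rho>0$ let $\Gamma(u)=\sqrt{\rho^2+u}-\rho$. Then $\Delta_\pm=0$ if and only if $R_\pm=\Gamma(E_\pm^2)$. As $\rho$ goes from $0$ to $\infty$, $\Gamma(E_+^2)$ goes from $R+\kappa^2$ to $(\sqrt R+\kappa)^2$. So $\Delta_+$ vanishes for our $m$ at some $\rho_*>0$.

This is a true pole. Indeed $\Gamma(E^2)/E^2$ is decreasing, so $E\mapsto\Gamma(E^2)/E$ is subadditive. This gives $1/\sx'\le1/\sx+1/\st$ at $\rho_*$, and hence $\mathsf g>0$ in \eqref{sing}.

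No other $\Delta_+$ vanishes at $\rho_*$. By strict concavity,
\[
\Gamma(E_+^2)+\Gamma(E_-^2)\le2\Gamma\big((\Omega_R^0)^2+\nu^2\big)<2(R+\kappa^2).
\]
So $\Delta_-$ can vanish at $\rho_*$ only for an index $m'>m$. For such an index either $p_{m'}=0$, or $h=0$ and there is no pole. The pole at $\rho_*$ therefore cannot cancel, a contradiction.

Only $p_0$ and, if $R$ is a square, $p_{\pm\sqrt R}$ remain. They satisfy $p_0+2p_{\sqrt R}=0$. Letting $\rho\to0$ and using \eqref{Tlim} gives $3p_0-2p_{\sqrt R}=0$. So both vanish.

\smallskip
\emph{Step 2: exchange of the two sites.} Let $\mathcal E=\{(m,h):m\in\{0,\kappa\}\text{ or }m(\kappa-m)=h\}$. This set is invariant under $m\mapsto\kappa-m$. We claim that for every relation there is another one, with coefficients $s^*$, such that
\begin{equation}\label{exch}
s^*_{\kappa-m,h}=s_{m,h}\qquad\text{for }(m,h)\notin\mathcal E .
\end{equation}
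Take $\rho$ small, depending on the finitely many $m$ in the relation. Put $I_0=\rho(1-\lambda)$ and $I_\kappa=\xi=\rho\lambda$. Let $\lambda$ go from $0$ to $1$ along a fixed path in the upper half plane. We realize these actions by $z_0=z_\kappa=\sqrt\rho$, $\bar z_0=\sqrt\rho(1-\lambda)$ and $\bar z_\kappa=\sqrt\rho\,\lambda$. The functions $\mu$ and $\Omega_{m,0}$ are analytic along the path.

Let $h\ge1$. At $\rho=0$ the operator $\cL$ on functions $e^{\im mx}\psi$ is diagonal, with integer entries $\sigma((m+\kappa\ell)^2+h)-\kappa^2\ell$. The value $R$ occurs at $(\ell,\sigma)=(0,+)$, and at most once more. By (B3), the matrix that governs the splitting at order $\rho$ is as follows.
\begin{itemize}
\item If $2m=\kappa(1-\ell)$ with $|\ell|\ge2$, the second index is $(\ell,+)$. The matrix is diagonal, with entries $I_0$ and $I_0-\ell(I_0-I_\kappa)$.
\item If $m\in\{0,\kappa\}$, the second index is $(\pm1,+)$. The discriminant is $(I_0-I_\kappa)^2+16I_0I_\kappa$.
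\item If $m(\kappa-m)=h$, the second index is $(-1,-)$. The discriminant is $(I_0+I_\kappa)^2-16I_0I_\kappa$.
\end{itemize}
In each case the two eigenvalues coincide only for real $\lambda\ne0,1$. Hence $\Omega_{m,h}$ continues along the path as a simple eigenvalue, uniformly in $h$. Outside $\mathcal E$ it remains equal to $R+I_0+O(\rho^2)$.

On the circle $|\Omega-R|=1/2$ the unperturbed resolvent is smooth in $1/h$ up to $1/h=0$, and each derivative costs a power of $\la\ell\ra$. The Neumann series converges in exponentially weighted spaces, which absorb these powers. So the continued eigenvalue minus $R$ is smooth in $1/h$, and the $c_{k,m}$ are continued as well.

Near $\lambda=1$ put $Q^*(\varphi)=e^{\im\varphi}Q(-\varphi)$. It solves the profile equation with
\[
\mu^*=\mu+\nu-\kappa^2,\qquad\nu^*=2\kappa^2-\nu,\qquad\xi^*=\rho-\xi,
\]
where $\mu,\nu$ are the exact frequencies. By the uniqueness in the proof of Lemma \ref{taylor}, it is the original family at $(\rho,\xi^*)$, up to a phase and a translation. The map $(\psi_1(\varphi),\psi_2(\varphi))\mapsto(\psi_1(-\varphi),e^{-2\im\varphi}\psi_2(-\varphi))$ transforms the eigenvalue problem with index $m$ into the one for $Q^*$ with index $\kappa-m$. Outside $\mathcal E$ we conclude that the continuation of $\Omega_{m,h}-m^2$ is
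\[
\Omega_{\kappa-m,h}(\rho,\xi^*)-(\kappa-m)^2+\kappa^2-\nu^* .
\]
For $(m,h)\in\mathcal E$ the two eigenvalues may be exchanged, but only indices in $\mathcal E$ appear. The extra multiples of $\nu^*=\Omega_{\kappa,0}(\rho,\xi^*)$ also have their index in $\mathcal E$. Likewise $F$ continues to a function of the same kind, plus a multiple of $\nu^*$. This proves the claim.

\smallskip
\emph{Step 3: all $s_{m,h}$ vanish.} Suppose that $s_{m,h}\ne0$ with $m<0$, and take $m$ minimal for this $h$. Apply \eqref{exch}, Step 1, \eqref{exch} and Step 1 in turn. We find that
\[
s^*_{\kappa-m,h},\qquad s^*_{m-\kappa,h},\qquad s_{2\kappa-m,h},\qquad s_{m-2\kappa,h}
\]
are all nonzero, which contradicts minimality. By Step 1, every relation is therefore supported in $\{R=\kappa^2,\ m\ge0\}$. This applies to $s^*$ too. Since $(\kappa-m)^2+h=2\kappa(\kappa-m)$ when $R=\kappa^2$, only $m=0,\kappa/2,\kappa$ remain.

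By \eqref{T1}, the term with $m=0$ has a pole at $\nu^2=-\kappa^4$. The term with $m=\kappa/2$ has a pole at $\nu^2=6\kappa^4$. Neither pole is shared by another term, since $T_1$ of $\Omega_{\kappa,0}$ is a Laurent polynomial in $\nu$. So these two coefficients vanish. The last one vanishes because the three sum to zero.

\smallskip
\emph{Step 4: the $c_{k,m}$.} It remains to consider $\sum s'_{k,m}c_{k,m}+s'c_\infty+s''=0$, where $k=0$ if $m=0$. Suppose that some $s'_{k,m}$ with $m\ne0$ is nonzero. Let $n$ be the largest value of $\lfloor k/2\rfloor$ among these, and choose $m$ attaining it with $|m|$ maximal. Assume $m>0$. The case $m<0$ is the same with $\nu$ replaced by $-\nu$.

We study the poles at $\nu_*=\kappa(2m+\kappa)$, where $\rho=\rho_*=2m(m+\kappa)>0$. Write $\eta=1/R$. For an index $m'$, the only factors in the perturbation series that can be singular near $(\nu,\eta)=(\nu_*,0)$ are the reciprocals of
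\[
\Omega^0_R+\ell\nu-\Omega^0_{(m'+\kappa\ell)^2+h}=\ell(\nu-2\kappa m'-\kappa^2\ell)+O(\eta^2).
\]
For given $m'$, at most one $\ell$ is singular. The correction is $O(\eta^2)$, so the coefficient of $\eta^k$ in a term with $i$ singular factors has a pole of order at most $i+\lfloor k/2\rfloor$.

In $T_1$ there is at most one singular factor. In $T_2$ there are at most three. Three occur only for $\ell=\pm1$, and for $\ell=1$ the corresponding term is $-\mathsf g^2/\delta_+^3$, the usual renormalization term of fourth order perturbation theory. The values $\ell=1$ and $\ell=-1$ are singular for $m'=m$ and $m'=m+\kappa$ respectively. For the latter index $\lfloor k/2\rfloor<n$, by the choice of $m$.

Thus, for $b=1,2$, the pole of order $n+2b-1$ in $T_b$ comes only from the coefficients of $\eta^{2n}$ and $\eta^{2n+1}$ in $\mathsf g^b\delta_+^{1-2b}$. From \eqref{sing},
\[
\delta_+=\nu-\nu_*-\tfrac12\rho^2\nu_*\eta^2(1+A\eta+O(\eta^2)),\qquad \mathsf g=\frac{4\rho}\st(1-\rho\eta+O(\eta^2)),
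\]
for some $A$. The vanishing of these two poles gives
\[
s'_{2n,m}+(nA-b\rho_*)\,s'_{2n+1,m}=0,\qquad b=1,2 .
\]
So both coefficients vanish, a contradiction. Finally, the pairs $(T_0,T_1)$ of $1$, $c_\infty$, $c_{0,0}$ are $(1,0)$, $(\rho,-1/\st)$, $(\rho,3/\st)$. They are independent.
\end{proof}

Let $|F|_{n,*}$ be the largest modulus of the derivatives of order at most $n$ of $F|_{\cF_1}$ at $I^0$.

\begin{lemma}\label{quant}
For every $r$ there are $n,C$ with the following property. Let $f_1,\dots,f_q$, $q\le r$, be generators with $k,a,b\le r$ and $|m|,h\le K$, where $K\ge1$. If they are linearly independent on $\cF_1$, then
\[
\max|s_i|\le CK^C\,\big|\textstyle\sum s_if_i\big|_{n,*}\qquad\text{for all }s\in\R^q .
\]
\end{lemma}
\begin{proof}
Up to finitely many choices, each $f_i$ is a fixed function, or $c_{k,m_i}$ with $k$ fixed, or $\Omega_{m_i,h_i}$ with $(m_i,h_i)\ne(\kappa,0)$. Form the matrix, with $q$ columns and infinitely many rows, of their Taylor coefficients at $I^0$.

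By Lemma \ref{taylor} the entries are rational functions over $\Q(\nu(I^0))$ of the variables $m_i,h_i,\Omega^0_{R_i}(\rho_0)$. Their denominators vanish for no allowed choice of indices. Such functions form a localization of a polynomial ring, which is Noetherian. So the ideal of the $q\times q$ minors is generated by finitely many of them.

If the $f_i$ are independent, one of these finitely many minors is nonzero. By Lemma \ref{arith} it is at least $cK^{-C}$, and its entries are at most $CK^C$. Cramer's rule concludes the proof.
\end{proof}

\section{Quasi-analyticity of the frequencies}\label{s:qa}

\begin{lemma}\label{twist}
Let $2\le k\le g$. Then $(\rho,\nu_1,\dots,\nu_k)$ are holomorphic coordinates on $\cF_k$ near $I^0$. There are real $b,c$ and $c_1>0$ such that the vector field
\[
Z=c\,\partial_\rho+\sum_{i\le k}(\nu_i+b\kappa_i)\partial_{\nu_i}
\]
satisfies, at $I^0$,
\[
Z\xi_k\ne0,\qquad |(1-Z)\Xi|\ge c_1(1+|\Xi|),\qquad\text{where }\ \Xi=\Lambda_\sigma(m,h)-\Lambda_{\sigma'}(m',h)+b(m-m'),
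\]
for all $h\ge1$ and all $(m,\sigma)\neq(m',\sigma')$.
\end{lemma}
\begin{proof}
By Lemma \ref{taylor}, the first derivatives of the frequencies at $(\rho,0)$ are algebraic functions of $\rho$ over $\Q$. Since $\rho_0$ is transcendental, a rational expression in them is nonzero at $\rho_0$ if it has a nonzero limit as $\rho\to0$. In this limit $d\nu_i=dI_0-d\xi_i$ by (B3), where $I_0=\rho-\sum\xi_i$. This proves the first assertion.

The quantities $Z\xi_k$ and $(1-Z)\Xi$ are affine functions of $(b,c)$. We claim that none of them is identically zero, including the limits $h=\infty$ when $\sigma=\sigma'$. Again we let $\rho\to0$. We use $c_0=ZI_0$ in place of $c$ and put $q(u)=u^2+bu-c_0$. Then $Z\xi_i=-q(\kappa_i)$. By \eqref{Tlim},
\[
(1-Z)(\Omega_{m,h}+bm)=h+\int q\,d\pi_m,\qquad \pi_m=\delta_m+\sum_{i\le k}\epsilon_i\,\delta_{\kappa_i},
\]
where $\epsilon_i$ is the number in \eqref{Tlim} for $\kappa=\kappa_i$.

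If $\sigma\ne\sigma'$, then $\pm(1-Z)\Xi$ is the sum of two such expressions. The coefficient of $c_0$ is congruent to $2$ modulo $4$, so it is nonzero.

If $\sigma=\sigma'$ it is their difference. We must show that the moments $M_0,M_1,M_2$ of $\pi_m$ determine $m$. For $m=0$ we have $M_0=1+4k>1$. For $m\ne0$ we have $\pi_m=\alpha\delta_m+\beta\delta_{m+h/m}$ with $\alpha\in\{1,-3\}$ and $\beta\in\{0,-4\}$. Here $\beta\ne0$ only if $m>0$ and $h<\infty$. The numbers
\[
M_0=\alpha+\beta,\qquad M_0M_2-M_1^2=\alpha\beta(h/m)^2
\]
determine $\alpha$ and $\beta$. If $\beta\ne0$ the second one determines $m$, and if $\beta=0$ then $M_1$ does. This proves the claim.

Choose $(b,c)$ outside the countably many zero sets, with $b\notin\Z$. The function $Z\Xi$ is bounded uniformly in the indices, so the inequality is clear when $|\Xi|$ is large. If $|\Xi|$ is bounded and $\sigma\neq\sigma'$, there are finitely many cases. If $\sigma=\sigma'$, then $|m-m'|\,|m+m'+\sigma b|$ is bounded, which leaves finitely many $(m,m')$. We conclude by compactness of $\{1,2,\dots,\infty\}$.
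\end{proof}

Let $\Pi_k:\cF_k\to\cF_{k-1}$ be the projection along the flow of $Z$. It is a real analytic submersion near $I^0$ and fixes $I^0$. Define, in a small neighborhood of $I^0$,
\[
\cG=\{I\in\cC:\ \Pi_k\circ\dots\circ\Pi_g(I)\in\cC\text{ for }2\le k\le g\}.
\]
By Lemma \ref{dens}, $\cG$ has density one at $I^0$. We call a function \emph{flat} at a real point if it vanishes there together with all its derivatives in the real directions.

\begin{proposition}\label{qa}
For almost every $I\in\cG$, every $F\in\mathcal W$ that is flat at $I$ vanishes identically on $\cF_1$ near $I^0$.
\end{proposition}
\begin{proof}
On $\cF_1$ all generators are holomorphic. So it suffices to prove the following for $2\le k\le g$. For almost every $I\in\cC\cap\cF_k$ with $\Pi_kI\in\cC$, if $F|_{\cF_k}$ is flat at $I$ then it is flat at $\Pi_kI$. By Fubini's theorem we may work on one real orbit of $Z$.

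Let $I(\zeta)$, $|\zeta|\le4\zeta_0$, be the complexified orbit, with $\zeta_0$ small and $I(0)\in\cF_{k-1}\cap\cC$ real. Put
\[
E=\{\zeta\in[-\zeta_0,\zeta_0]:I(\zeta)\in\cC\},\qquad
\mathcal D=\{|{\rm Re}\,\zeta|<\zeta_0,\ \ {\rm dist}({\rm Re}\,\zeta,E)<{\rm Im}\,\zeta<3\zeta_0\}.
\]
Then $\mathcal D$ is a Jordan domain with rectifiable boundary, and the boundary contains $E$.

We claim that $I(\zeta)$ is $k$-good for $\zeta\in\mathcal D$. Since $m'-m=\kappa\cdot\ell$, each divisor is $\D=(\nu+b\kappa)\cdot\ell+\Xi$. Along the orbit $\nu+b\kappa$ is proportional to $e^\zeta$. Hence
\[
\widetilde\D(\zeta):=e^{-\zeta}\D(I(\zeta))={\rm const}+e^{-\zeta}\Xi(I(\zeta)).
\]
If $(m,\sigma)=(m',\sigma')$, then $\widetilde\D$ is constant. Otherwise let $t=(Z-1)\Xi(I^0)$, which is real. The first and second derivatives of $\Xi$ are bounded uniformly in the indices, and its differential at $I^0$ is complex linear by Proposition \ref{kam}(ii). By Lemma \ref{twist}, the real differential of $\widetilde\D$ differs from multiplication by $t$ by at most $|t|/10$. This holds if $\zeta_0$ and the neighborhood of $I^0$ are small, independently of the indices.

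Let $\zeta'\in E$ be nearest to ${\rm Re}\,\zeta$. Then $|\zeta-\zeta'|\le\sqrt2\,{\rm Im}\,\zeta$. So $w=\widetilde\D(\zeta)-\widetilde\D(\zeta')$ satisfies $|{\rm Im}\,w|\ge|w|/2$. Since $\widetilde\D(\zeta')$ is real, it follows that $|\widetilde\D(\zeta)|\ge|\widetilde\D(\zeta')|/2$. Thus $|\D(I(\zeta))|\ge\gamma\la\ell\ra^{-\tau}$, which proves the claim.

By Proposition \ref{kam}(ii) and Lemma \ref{exp}, for $F\in\mathcal W$ and any derivative $\partial^\beta$ along $\cF_k$, the function $(\partial^\beta F)(I(\zeta))$ is holomorphic in $\mathcal D$ and smooth up to the boundary. Fix $\beta$ and a finite set of generators, and choose a basis of the span of the corresponding functions on $\mathcal D$. Its Wronskian is holomorphic, continuous up to the boundary and not identically zero. By the Luzin--Privalov theorem \cite{Koo}, such a function cannot vanish on a subset of the boundary of positive length. So the Wronskian is nonzero at almost every point of $E$.

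If $F$ is in the span of these generators and is flat at such a point, then $(\partial^\beta F)(I(\zeta))$ vanishes on all of $\overline{\mathcal D}$, and in particular at $\zeta=0$. There are only countably many choices of $\beta$ and of the finite set.
\end{proof}

\section{Melnikov conditions of all orders}\label{s:mel}

Let $\cG'$ be the set of $I\in\cG$ with all $\xi_i>0$ for which Proposition \ref{qa} holds. Let $|F|_{n,I}$ be the largest modulus of the real derivatives of $F$ of order at most $n$ at $I$.

\begin{proposition}\label{transfer}
Let $I\in\cG'$. For all $r,n$ there are $n',C$ such that $|F|_{n,*}\le C|F|_{n',I}$ for every linear combination $F$ of at most $r$ generators with $k,a,b\le r$.
\end{proposition}
\begin{proof}
It suffices to show that every sequence $F_i$ of such combinations has a subsequence along which the inequality holds, with some fixed $n'$ and $C$. Pass to a subsequence along which the types of the generators are fixed, and each index $m$ or $h$ is either constant or tends to infinity in modulus. Assume also that the ratios of the logarithms of the moduli of the unbounded indices converge in $[0,\infty]$. Two unbounded indices are on the same \emph{level} if this limit is finite and nonzero. We argue by induction on the number of levels, for all $r$ and $n$ at once.

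If there are no levels, the $F_i$ lie in a fixed finite dimensional space. For large $n'$, the kernel of $|\cdot|_{n',I}$ on this space consists of flat functions. By Proposition \ref{qa} it is contained in the kernel of $|\cdot|_{n,*}$, and the inequality follows.

Otherwise let $K=K_i$ be the largest modulus of an index. The indices of the top level exceed $K^{\beta}$ for some $\beta>0$. Write $F_i=V_i+\sum_js_jf_j$. Here $V_i$ lies in the fixed space $V$ spanned by the generators with constant indices, and the $f_j$ are distinct generators with an unbounded index.

On $\cF_1$, the intersection of $V$ with the span of the family of Proposition \ref{indep} is finite dimensional. So it involves only finitely many members of that family. For large $i$ the $f_j$ are therefore independent modulo $V$ on $\cF_1$. Lemma \ref{quant} gives $n_0\ge n$ and $C_0$ such that
\[
|s_j|\le CK^{C_0}|F_i|_{n_0,*}.
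\]
Replace each $f_j$ having a top level index by its expansion from Lemma \ref{exp}. We use \eqref{E2}, \eqref{E3} or \eqref{E4} if $m$ is on the top level, and \eqref{E1} if only $h$ is. Choose $M$ so that the errors are $O(K^{-C_0-1})$. We obtain $F_i=F_i'+E_i$, where the sequence $F_i'$ has fewer levels and
\[
|E_i|_{n',I}+|E_i|_{n',*}\le C_{n'}K^{-1}|F_i|_{n_0,*}\qquad\text{for every }n'.
\]
By induction, $|F_i'|_{n_0,*}\le C|F_i'|_{n',I}$ along a subsequence, for some $n'\ge n_0$. Hence
\[
|F_i|_{n_0,*}\le C|F_i|_{n',I}+CK^{-1}|F_i|_{n_0,*},
\]
and the last term is absorbed for large $i$.
\end{proof}

\begin{proposition}\label{weak}
For almost every $I\in\cG'$ and every $r$ there are $c,\alpha>0$ with the following property. Let $f=k_0+\sum_{j\le r}k_jf_j$, where the $k_j$ are integers, not all zero, and the $f_j$ are distinct functions among $\Omega_{m,h}$, $c_{0,m}$, $c_\infty$. If $k_1,\dots,k_r$ and all indices are at most $K$ in modulus, $K\ge2$, then $|f(I)|\ge cK^{-\alpha}$.
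\end{proposition}
\begin{proof}
We may assume $|k_0|\le CK^3$, so that the number of such $f$ is polynomial in $K$. By Proposition \ref{indep}, Lemma \ref{quant} and Proposition \ref{transfer}, every $I\in\cG'$ belongs to one of the countably many sets
\[
\cG_{n,A}=\{I:\ |f|_{n,I}\ge K^{-A}\text{ for all }K\ge2\text{ and all such }f\}.
\]
Fix $n$ and $A$. The derivatives of $f$ of positive order are $O(K)$. Cover the parameter domain by cubes of side $cK^{-A-1}$. On each cube that meets $\cG_{n,A}$, either $f$ or one of its directional derivatives of order at most $n$ is at least $cK^{-A}$ in modulus. By the sublevel estimate, $\{I\in\cG_{n,A}:|f(I)|\le\eta\}$ has measure at most $CK^C\eta^{1/n}$.

Take $\eta=K^{-\alpha}$ with $\alpha$ large and apply the Borel--Cantelli lemma. For almost every $I\in\cG_{n,A}$ the inequality holds with finitely many exceptions. Letting $\eta\to0$ shows that each exceptional $f$ is nonzero almost everywhere on $\cG_{n,A}$.
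\end{proof}

\begin{proof}[Proof of Theorem \ref{mel}]
Let $\cI$ be the set on which Proposition \ref{weak} holds. It has density one at $I^0$ in $\{\xi_i>0\}$. Item (i) is Proposition \ref{kam}(iii).

For (ii), let $f$ be the divisor in \eqref{melest} and put $h_i=|n_i|^2$. Let $\alpha\geq1$ be given by Proposition \ref{weak} for $r+g$ terms. Put
\[
K_0=\max\{r,\kappa_1,\dots,\kappa_g,\la\ell\ra,\mathsf j_3^2\},\qquad K_{l+1}=C_1K_l^{2\alpha},
\]
with $C_1$ large. For some $l\le2r$, none of the numbers $|m_i|,h_i$ lies in $(K_l,K_{l+1}]$. We modify $f$ as follows.
\begin{itemize}
\item If $|m_i|>K_{l+1}$, replace $\Omega_{m_i,h_i}$ by $m_i^2+h_i+c_\infty$.
\item If $|m_i|\le K_l$ and $h_i>K_{l+1}$, replace it by $m_i^2+h_i+c_{0,m_i}$.
\end{itemize}
By Lemma \ref{exp}, the resulting $f'$ satisfies $|f-f'|\le CK_{l+1}^{-1/2}$ at $I$. If the coefficients of $f'$ are not all zero, Proposition \ref{weak} gives $|f(I)|\ge\frac c2K_l^{-\alpha}$. This implies \eqref{melest} with a larger exponent.

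Suppose that all coefficients of $f'$ vanish. The indices $(\kappa_i,0)$ are not normal, so $\ell=0$. The factors that were not replaced pair up as in a resonant monomial. The replaced factors have signs that sum to zero. There are at most three of them: either $b\le3$, or each has $|j|>\mathsf j_3$ and there are at most two. So there are none, or two with opposite signs. In the latter case admissibility shows that they have the same $m$, and $k_0=0$ shows that they have the same $h$. Thus the monomial is resonant.
\end{proof}

\section{Birkhoff normal form}\label{s:bnf}

\begin{proof}[Proof of Theorem \ref{bnf}]
Let $K\ge1$. For $w=3,\dots,r$ in turn, let $\mathcal P_w$ be the sum of the non-resonant monomials of order $w$ with $\mathsf j_3\le K$ in the current Hamiltonian. Solve $\{\cH_2,\chi_w\}+\mathcal P_w=0$ and compose with the time one flow of $\chi_w$. All monomials of $\chi_w$ have $b\ge2$. The same is true of all the new terms, and these have order larger than $w$.

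By \eqref{melest} and Lemma \ref{reg}(iii), the coefficients of the $\chi_w$, and of all terms of order at most $r$, are bounded by $CK^{C_r}e^{-s|\ell|}$. Here $s>0$, and $C_r$ does not depend on $p$. Monomials of order $3$ have $\mathsf j_3=1$. So the factor $K^{C_r}$ is absent for $\chi_3$ and for the terms of order $4$.

Increase $C_r$ if necessary. By Lemma \ref{reg}(i), the flows are analytic for $|\Y|+\|a\|_p\le cK^{-C_r}$. On this domain the new Hamiltonian minus $\cH_2$ has a vector field bounded by $CK^{C_r}$. For the contribution of $\cH_2$ itself, note that its increment is an integral of $-\mathcal P_w$ along the flow of $\chi_w$. We obtain
\[
\cH\circ\mathcal T=\cH_2+\mathcal Z+\mathcal R_1+\mathcal R_2 .
\]
Here $\mathcal Z$ consists of $\mathfrak h$ and resonant monomials, $\mathcal R_1$ of monomials of orders $4$ to $r$ with $\mathsf j_3>K$, and $\mathcal R_2$ vanishes to order $r+1$.

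Take $K=\delta^{-\beta_r}$ with $\beta_r$ small, depending on $r$ and $C_r$. Lemma \ref{reg}(ii) and the Cauchy estimates give
\[
\delta\|\partial_{\bar a}\mathcal R_1\|_p+|\partial_\theta\mathcal R_1|\le C\delta^4K^{d/2-p},\qquad
\delta\|\partial_{\bar a}\mathcal R_2\|_p+|\partial_\theta\mathcal R_2|\le C\delta^{r}.
\]
The displacement of $a$ and $\Y$ is dominated by that due to $\chi_3$. This gives the bounds on $\mathcal T$ and $\mathcal T^{-1}$.
\end{proof}

\section{Proof of Theorem \ref{main}}\label{s:end}

Fix $I\in\cI$, $p>d/2$ and $r\ge5$. By Lemma \ref{birk}, the initial datum has coordinates with $|\Y|+\|a\|_p\le C_0\delta$. Apply Theorem \ref{bnf} with $10C_0\delta$ in place of $\delta$. As long as the solution stays in the domain of the normal form, the new coordinates satisfy
\[
\Big|\frac{d}{dt}\|a\|_p^2\Big|+|\dot\Y|\le C\delta^{2+N_r(p)} .
\]
By a continuity argument and local well-posedness in $H^p$, we get
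\[
\|a(t)\|_p\le3C_0\delta,\qquad|\Y(t)-\Y(0)|\le\delta^2\qquad\text{for }|t|\le c\,\delta^{-N_r(p)}.
\]
The changes of variables alter $\Y$ by $O(\delta^2)$ and $\|a\|_p$ by a bounded factor. In the adapted coordinates,
\[
I_{\kappa_i}(v)=\xi_i+\Y_i,\qquad I_0(v)=\rho+\Y_0-\sum_{i\ge1}(\xi_i+\Y_i)-\sum_j|a_j|^2 .
\]
Both estimates of Theorem \ref{main} follow, for any $N(p)<\sup_rN_r(p)$. This supremum exceeds $2$ for every $p>d/2$ and tends to infinity with $p$. \qed

\appendix

\section{An arithmetic lemma}

\begin{lemma}\label{arith}
Fix a polynomial with rational coefficients. Evaluate it at $\rho_0$, at integers of modulus at most $K$, and at numbers $\Omega^0_R(\rho_0)$ with $1\le R\le K$. The value is either zero or at least $cK^{-C}$ in modulus. It is zero only if the same expression vanishes for all $\rho>0$.
\end{lemma}
\begin{proof}
Clear denominators, and let $A_\varsigma$ be the values obtained for all choices $\varsigma$ of the signs of the square roots. The coefficients of $\prod_\varsigma(X-A_\varsigma)$ are integer polynomials in $\rho_0$, of bounded degree and of height at most $CK^C$. The lowest nonzero coefficient is at least $cK^{-C}$ in modulus, because $\rho_0$ is of finite type. Up to sign it is the product of the nonzero $A_\varsigma$, and each of these is at most $CK^C$. For the last assertion, a nonzero function algebraic over $\Q(\rho)$ has only algebraic zeros.
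\end{proof}

\section{Smoothness in Proposition \ref{kam}}\label{a:smooth}

Fix $k$. All $C^k$ norms are taken on the product of $\mathsf X$ and the parameter domain. Define $\|A\|_{s,i}$ as $\|A\|_s$, with $C^i$ norms in place of sup norms. Put
\[
L_n=1+\max_{1\le i\le k}\big(\|P_n\|_{s_n,i}+\|\Lambda_{n,\sigma}-\sigma R\|_{C^i}\big)^{1/i}.
\]
We claim that $L_{n+1}\le C_k^{n+1}L_n$.

First consider the multiplier $\chi(|\D_n|\la\ell\ra^\tau/\gamma)/\D_n$. Its $C^i$ norm is at most $C\la\ell\ra^CL_n^i$. To see this, note that the only non-smooth part of $\D_n$ is $\sigma R-\sigma'(m'^2+h)$, and distinguish three cases.
\begin{itemize}
\item If $\sigma=\sigma'$ and $m=m'$, this part is absent.
\item Let $\sigma=\sigma'$ and $m\ne m'$. For $|m|\le C\la\ell\ra$, its derivatives in the charts are bounded by powers of $\la\ell\ra$. Elsewhere the cutoff equals $1$ and $1/\D_n=m^{-1}/(\D_n/m)$, where $\D_n/m$ is smooth and bounded away from zero.
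\item If $\sigma\ne\sigma'$, argue in the same way with $R$ in place of $m$.
\end{itemize}

Next, a derivative of order $i$ of a product of $j$ factors has at most $j^i$ terms. In each term the undifferentiated factors have small norm. The shifts cost a power of $\sum\la\ell_u\ra$, where the $\ell_u$ are the harmonics of the factors, and the exponent does not depend on $j$. This power is absorbed by the loss $s_n-s_{n+1}=2^{-n-1}$, at the price of a factor $(Cj2^n)^C$. Summing the series for $P_{n+1}$ proves the claim.

Hence $\|\Lambda_{n+1}-\Lambda_n\|_{C^k}\le\exp(C_k(n+1)^2)$ for every $k$, while the $C^0$ norm is $O(\exp(-(3/2)^n))$. The interpolation inequalities on Lipschitz domains show that $\sum_n(\Lambda_{n+1}-\Lambda_n)$ converges in every $C^k$.

\section{Proof of the expansion (\ref{E4})}\label{a:line}

On functions of $\varphi\in\T^g$ write $\partial_x=\kappa\cdot\partial_\varphi$ and $\partial_t=-\nu\cdot\partial_\varphi$, and put $V=2Q\widetilde Q-\mu$. We look for solutions of the linearized equation with $h=0$ of the form $e^{\im mx-\im\int E\,dt}(A,B)$, with $\partial_xE=0$. The equations are
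\begin{align*}
(E-m^2)A+2\im mA_x+\im A_t+A_{xx}-VA-Q^2B&=0,\\
-(E+m^2)B+2\im mB_x-\im B_t+B_{xx}-VB-\widetilde Q^2A&=0 .
\end{align*}
Insert the formal series
\[
E=m^2+\sum_{k\ge0}E_km^{-k},\qquad A=1+\sum_{k\ge1}A_km^{-k},\qquad B=\sum_{k\ge2}B_km^{-k}.
\]
At order $m^{-k}$ the equations express $E_k+2\im\partial_xA_{k+1}$ and $B_{k+2}$ in terms of earlier coefficients. We let $E_k$ be the part with $\kappa\cdot\ell=0$, and invert $\partial_x$ on the rest. No small divisors appear, so the coefficients are analytic. Their means $e_k=\int E_k\,d\varphi$ are analytic functions of $I$, and $E_0=c_\infty$. Truncating the series gives solutions up to an error $O(|m|^{-M})$.

Fix a real torus near $I^0$ and a large $|m|$. Let $Z_m(t)$ be the differential of $e^{-\im\vartheta}z_m$ along the torus solution, applied to $e^{\im mx}(A,B)$. This differential is bounded on $L^2$, uniformly in $m$. On exact solutions of the linearized equation it evolves with frequency $\Omega_{m,0}$. Hence
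\[
\im\dot Z_m=(\Omega_{m,0}-E)Z_m+O(|m|^{-M}).
\]
At the plane wave the differential is $\alpha_mq_m+\beta_m\bar q_{-m}$ by (B2), and $|\alpha_m|^2-|\beta_m|^2=1$ because $\Phi$ is symplectic. For $I$ near $I^0$ and $|m|$ large we therefore have $|Z_m-\alpha_m|\le1/2$, so $\log Z_m$ is bounded.

Divide by $Z_m$ and average in time. This gives \eqref{E4} in the sup norm when $\nu$ is rationally independent. Such $I$ are dense, so it holds for all real $I$ near $I^0$ with $\xi_i\ge0$. By Lemma \ref{birk}, the remainder is bounded in every $C^n$ uniformly in $m$. Since $M$ is arbitrary, interpolation gives \eqref{E4} in every $C^n$.

\end{document}
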